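# The Kaplan–Yorke conjecture and the dimension of ergodic measures of typical smooth maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any $C^2$ map of a closed manifold, invertible or not, and make one small random $C^\infty$ perturbation. We prove that almost surely every ergodic measure of the new map with positive entropy and finite Lyapunov exponents is exact dimensional, and that its dimension is an explicit function of its entropy and exponents. No hyperbolicity, domination or separation is assumed. For SRB measures this is the Kaplan–Yorke conjecture. The result holds simultaneously for all parameters of a finite-dimensional family, and it has a $C^r$-generic version. As consequences we compute the dimension of generic repellers in every dimension and the stable dimension of typical saddle sets with overlaps, and we show that Gibbs $u$-states of generic diffeomorphisms are SRB.

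## 1. Introduction

Let $f$ be a $C^2$ map of a closed $d$-dimensional manifold $M$. Let $\mu$ be an ergodic invariant probability measure with entropy $h$ and Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. The upper and lower pointwise dimensions of $\mu$ at $x$ are the upper and lower limits of $\log\mu(B(x,r))/\log r$ as $r\to0$. If both equal one constant almost everywhere, $\mu$ is *exact dimensional*. That constant is then also its Hausdorff dimension and its information dimension.

For surface diffeomorphisms, the entropy and the exponents determine the dimension (Young [Y]). In general they do not, because of non-conformality and because of overlaps. Mihailescu [Mi] illustrates the second difficulty with hyperbolic skew products in which the number of preimages varies from point to point and unstable directions depend on the past. For these he obtains estimates of the stable dimension rather than a formula.

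Kaplan and Yorke conjectured that such difficulties disappear for typical systems [KY, FKYY]. In the formulation of Eckmann and Ruelle [ER], an SRB measure should typically have dimension
$$D_{KY}=j+\frac{\lambda_1+\dots+\lambda_j}{|\lambda_{j+1}|},\qquad j=\max\{i:\lambda_1+\dots+\lambda_i\ge0\},$$
with $D_{KY}=d$ if $j=d$. Here an *SRB measure* has a positive exponent and absolutely continuous conditional measures on unstable manifolds. Zero exponents are allowed.

### Previous results

* $D_{KY}$ is an upper bound (Ledrappier [L]). Equality holds for SRB measures of surface diffeomorphisms [Y].
* Ledrappier and Young [LY1] expressed the entropy through the exponents and certain partial dimensions. Hyperbolic measures are exact dimensional for diffeomorphisms [BPS] and local diffeomorphisms [Sh]. These theorems do not determine the partial dimensions.
* The Kaplan–Yorke formula holds for compositions of independent, sufficiently random diffeomorphisms [LY2].
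* For deterministic systems it is also known in special families of skew products, such as those in [AY, KMY, GH]. Tsujii [Ts] proved that physical measures with positive exponent sum of generic partially hyperbolic surface endomorphisms are absolutely continuous.
* For repellers, Feng and Simon [FS] treated certain transversal families. Li, Pan, Tong and Xu [LPTX] recently proved the expected dimension formula for $C^r$-generic repellers on surfaces, $r>1$.

To my knowledge, the conjecture was open even for Axiom A attractors in dimension three.

### Results

Call $\mu$ **admissible** if it is ergodic, $h>0$, and $\log|\det Df|\in L^1(\mu)$. The last condition says that all exponents are finite, and it is automatic for local diffeomorphisms. Define
$$D(h,\lambda)=\max\Big\{\sum_{i=1}^d\gamma_i:\ 0\le\gamma_i\le1,\ \sum_{\lambda_i>0}\gamma_i\lambda_i\le h,\ \sum_{\lambda_i\le0}\gamma_i|\lambda_i|\le h\Big\},\tag{1}$$
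and write $D(\mu)$ for its value at the entropy and exponents of $\mu$. An exchange argument shows that maximizers are *greedy*: within each of the two groups of exponents, $\gamma_j>0$ and $|\lambda_i|<|\lambda_j|$ imply $\gamma_i=1$.

We now specify the perturbation. Embed $M$ in $[0,1]^N$, and let $\pi$ be the nearest-point projection of a tubular neighbourhood onto $M$. Fix $\phi\in C_c^\infty((-2,2)^N)$ equal to $1$ on $[-1,1]^N$. Put
$$\Phi_a(x)=\sum_{n\ge1}\ \sum_{j\in\{0,\dots,2^n\}^N}c_n\,a_{n,j}\,\phi(2^nx-j),\qquad c_n=\kappa2^{-n^2},\qquad f^a=\pi\circ(f+\Phi_a).$$
The $a_{n,j}$ are independent and uniform in $[-1,1]^N$, and $\kappa>0$ is any constant that is small in terms of $M$. The law of $\Phi_a$ has compact support in $C^\infty$ and does not depend on $f$, as in the notion of prevalence [HSY]. The perturbation is chosen once, and then the single map $f^a$ is iterated.

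**Theorem A.**

1. *For every $C^2$ map $f:M\to M$, almost surely every admissible measure $\mu$ of $f^a$ is exact dimensional with dimension $D(\mu)$. More generally, let $(f_p)_{p\in[0,1]^k}$ be bounded in $C^2$ and Lipschitz in $p$ for the $C^1$ norm. Then almost surely the conclusion holds for $f_p^a$ for every $p$.*
2. *Let $2\le r\le\infty$. For $f$ in a residual subset of $C^r(M,M)$, every admissible measure $\mu$ has upper pointwise dimension $D(\mu)$ almost everywhere. In particular, by [BPS], if $f$ is a diffeomorphism and $\mu$ is hyperbolic, then $\mu$ is exact dimensional with dimension $D(\mu)$.*

SRB measures satisfy $h=\sum_{\lambda_i>0}\lambda_i$ [LY1, QZ], and then the greedy solution of (1) gives $D(\mu)=D_{KY}$. Thus we obtain:

**Corollary B (the Kaplan–Yorke conjecture).** *For the maps in Theorem A(1), every ergodic SRB measure with finite exponents is exact dimensional with dimension $D_{KY}$. The same holds for every hyperbolic ergodic SRB measure of a $C^r$-generic diffeomorphism, $2\le r\le\infty$.*

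In the next two statements, *typical* means as in either part of Theorem A.

**Corollary C.** *For a typical diffeomorphism, the Ledrappier–Young partial dimensions of every ergodic measure are greedy. Every ergodic Gibbs $u$-state is SRB. In particular, every attractor with a dominated splitting $E^{uu}\oplus E^{cs}$, with $E^{uu}\neq0$ uniformly expanded, carries an SRB measure.*

Earlier results identifying Gibbs $u$-states with SRB measures concern low dimensions or require non-integrability hypotheses; see [ALOS, COP, BEFR].

**Corollary D.** *For a typical map, in any dimension, the Hausdorff and box dimensions of every repeller equal the zero of its subadditive singular value pressure.*

Finally, the stable dimension studied in [Mi] typically does not depend on the preimage counting function.

**Corollary E.** *Let $g$ be a surface map as in Theorem A(1). Let $X$ be a transitive locally maximal hyperbolic set of saddle type containing no critical point. Let $t^s$ be the zero of $t\mapsto P(t\log|Dg|_{E^s}|)$, and let $\mu$ be the corresponding equilibrium state. Then for small $r>0$,*
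$$\dim_H\big(W^s_r(x)\cap X\big)=\min\{1,t^s\}\quad\text{for $\mu$-almost every }x.$$

The theorem does not decide whether a given map is typical. It does not treat flows or restricted classes of maps, such as conservative maps or skew products. Apart from Corollary C, it does not assert that SRB measures exist.

### Method

An orbit segment of length $T$ that visits a bump of radius $2^{-T^{1/3}}$ exactly once receives there a random kick of subexponential size. At exponential scales this is as effective as the independent noise in [LY2]. An orbit that receives no new kick for a long time must be copying orbits already exposed, and this costs entropy. Balancing the two effects gives (1).

We combine them in a high-moment estimate that does not mention invariant measures. Its error probability is small enough for a union bound over initial points, target balls and parameters. The union bound over initial points is what permits zero exponents.

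Large families of perturbations were used to separate orbits in [KH, Ts]. The use of Markov approximation to treat all ergodic measures at once follows [JR, BSS]. The markings in §3 are a variant of Mañé's partition [Ma], and property (W2) is a form of the Ornstein–Weiss return time theorem [OW].

## 2. Parameters and linear estimates

We use the supremum norm $|\cdot|$ on $\mathbb R^N$. A **datum** consists of:

* a positive integer $\Lambda$;
* rationals $\lambda_1\ge\dots\ge\lambda_d$, $H>0$ and $\alpha\in(0,1)$, with $\alpha d\le H$ and with $\alpha\le|\lambda_i|$ whenever $\lambda_i\ne0$;
* a rational $\varepsilon\in(0,\alpha/10)$ such that distinct values of the $\lambda_i$ differ by at least $5\varepsilon$;
* a rational $\theta>0$, sufficiently small in terms of $M$ and the preceding items;
* a negative integer power $\delta_*$ of $2$, with alphabet $\mathcal A=\{0,\dots,1/\delta_*\}^N$;
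* a stationary Markov measure $\beta$ on $\mathcal A^{\mathbb Z}$, of finite order, with positive rational transition probabilities.

There are countably many data. Fix one. From now on $\lambda_i$ denotes the numbers in the datum, and the exponents of a measure are written $\lambda_i(\mu)$.

Put $D=D(H,\lambda)$ and fix a maximizer $\gamma$. The indices with $\lambda_i>0$ form the *plus side*, and the others form the *minus side*. Let $D^\pm$ be the sum of the $\gamma_i$ on each side.

Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $M$ and $\Lambda$. The integer $T$ is always sufficiently large in terms of all other fixed quantities. In particular, factors $e^{o(T)}$ may be absorbed in $e^{O(\varepsilon T)}$.

Write $\mathbb R^d=\bigoplus V_\lambda$, where $V_\lambda$ is spanned by the coordinate vectors with $\lambda_i=\lambda$. Let $\|u\|$ be the largest Euclidean norm of a component $u^\lambda$. An exponent $\lambda$ is **visible** in $u$ if $\|u^\lambda\|\ge\|u\|/10$.

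A matrix is **adapted** if it preserves each $V_\lambda$ and its singular values there lie in $[e^{\lambda-\varepsilon},e^{\lambda+\varepsilon}]$. A **chain** is a finite sequence $(u_k)$ satisfying
$$\|u_{k+1}-A_ku_k\|\le\eta\|u_k\|$$
with adapted $A_k$. Here $\eta\in(0,1)$ is fixed, depending on $(\lambda_i)$ and $\varepsilon$, so that the next lemma holds. Every smallness condition on $\theta$ will have the form $C\theta\le\eta$.

**Lemma 1.** *If $(u_k)$ is a chain and $\lambda$ is visible in $u_k$, then for every index $l$,*
$$\|u_k\|\le10\,e^{\lambda(k-l)+2\varepsilon|k-l|}\,\|u_l\|.$$

*Proof.* Put $p_l=\max_{\lambda'\ge\lambda}\|u_l^{\lambda'}\|$. Suppose $\|u_l\|\le10p_l$, as is the case for $l=k$. For small $\eta$,
$$p_{l+1}\ge(e^{\lambda-\varepsilon}-10\eta)p_l\ge e^{\lambda-2\varepsilon}p_l.$$
The components of $u_{l+1}$ with $\lambda'<\lambda$ have norm at most $10(e^{\lambda-4\varepsilon}+\eta)p_l\le10p_{l+1}$. Induction proves the claim for $l\ge k$.

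For $l<k$, reverse the sequence. It satisfies the same kind of recursion with matrices $A_k^{-1}$, exponents $-\lambda_i$, and a relative error that tends to $0$ with $\eta$. ∎

**Lemma 2.** *Let $J\subset\mathbb R$ be an interval and $R>0$. Suppose that $\zeta\in\bigoplus_{\lambda\in J}V_\lambda$ and $\|v'-v-\zeta\|\le\|\zeta\|/2$, and that:*

* *either $\|v\|\le R$, or every exponent visible in $v$ lies to the right of $J$;*
* *either $\|v'\|\le R$, or every exponent visible in $v'$ lies to the left of $J$.*

*Then $\|\zeta\|\le40R$.*

*Proof.* Let $s=\max(\|v\|,\|v'\|)$. Since $\|\zeta\|\le4s$, it suffices to exclude $s>10R$.

In that case, the components of $v$ in or to the left of $J$ have norm at most $s/10$. So do the components of $v'$ in or to the right of $J$. Looking at the components in $J$ gives $\|\zeta\|\le2s/5$, hence $\|v'-v\|\le3s/5$. But one of the two vectors has a component of norm $s$, and the corresponding component of the other has norm at most $s/10$. This is a contradiction. ∎

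**Lemma 3.** *Let $Y\subset\mathbb R^d$ be compact. Suppose that, for each $i$, any two points of $Y$ that agree in all coordinates after the $i$-th differ by at most $r_i$ in the $i$-th. Then $\operatorname{Leb}(Y)\le\prod_i r_i$.*

*Proof.* The fibres in the first coordinate have length at most $r_1$. The projection that forgets this coordinate has the same property in dimension $d-1$. Apply Fubini's theorem and induction. ∎

## 3. Regular orbits and bundles

Intervals of times are intervals of integers. Set
$$I=[-2T,2T],\qquad\rho=e^{-\alpha T},\qquad n=\lceil T^{1/3}\rceil,\qquad m=\lceil T^{1/4}\rceil.$$

An orbit $y=(y_k)_{k\in I}$ of a $C^1$ map $g$ is **regular** if there are isomorphisms $L_k:\mathbb R^d\to T_{y_k}M$, adapted matrices $A_k$ and numbers $\delta_k>0$ such that:

* **(R1)** $\|L_{k+1}^{-1}\,D_{y_k}g\,L_k-A_k\|\le\theta$;
* **(R2)** $\|L_k\|\le1$ and $\|L_k^{-1}\|\le\theta/\delta_k$;
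* **(R3)** $\delta_{k+1}/\delta_k\in\{\frac12,1,2\}$, and $\delta_k=\delta_*$ for all but at most $\varepsilon^2T$ indices.

These conditions imply $e^{-\varepsilon T}\le\delta_k\le\theta$.

A **word** is an element $w\in\mathcal A^{[-2T,2T+m)}$. For $k\in I$, write $w[k]=(w_k,\dots,w_{k+m-1})$. The orbit $y$ **follows** $w$ if $|y_k/\delta_*-w_k|\le1$ for all $k\in I$. The word is **normal** if:

* **(W1)** for every subinterval $J$, the cylinder defined by $w|_J$ has $\beta$-measure at least $e^{-H|J|-\varepsilon T}$;
* **(W2)** at most $\varepsilon^2T/|\mathcal A|$ indices $k\in I$ satisfy $w[k]=w[l]$ for some $l\in I\setminus\{k\}$.

By (W1), normal words have at most $e^{H|J|+\varepsilon T}$ different restrictions to $J$.

A **bundle** for $g$ is a set of normal words that agree on $[-2T,-T)$, each word $w$ being followed by a regular $g$-orbit $y^w$, such that for all $w,w'$ in the set, possibly equal:

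* **(B1)** $|y^w_k-y^{w'}_k|\le\rho$ for $k=-2T$ and for $k=0$;
* **(B2)** if $k,l\in I$ and $w[k]\ne w'[l]$, then $|y^w_k-y^{w'}_l|\ge3\cdot2^{-n}$.

Let $\mathcal N_T(g)$ be the largest cardinality of a bundle. There are finitely many choices of words and of sequences $(\delta_k)$, the other objects range over compact sets, and all conditions are closed. Hence $\mathcal N_T$ is upper semicontinuous in the $C^1$ topology.

**Proposition 4.** *There is $C_0=C_0(M,\Lambda)$ with the following property. For every datum, every sufficiently small $\kappa$ and every $K>0$, we have, for all large $T$ and all $f$ with $\|f\|_{C^2}\le\Lambda$,*
$$\mathbb P\big(\mathcal N_T(f^a)>e^{3HT+C_0\varepsilon T}\rho^D\big)\le e^{-KT}.$$

This is the main estimate, and it is proved in §4. We first need two ways of comparing orbits.

Let $\mathcal M$ consist of all $f$ and $f^a$ with $\|f\|_{C^2}\le\Lambda$. These maps are uniformly bounded in $C^2$. Fix a common Lipschitz constant $\Lambda_1\ge2$ and an integer $\Gamma>4\Lambda_1+3$.

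A **marking** of a regular orbit records the sequence $(\delta_k)$ and, for each $k$ with $\delta_k\ne\delta_*$, the residue modulo $\Gamma$ of some $\nu_k\in\mathbb Z^N$ with $|y_k/\delta_k-\nu_k|\le1$. By (R3) and the usual bound on binomial coefficients, there are $e^{O(\varepsilon T)}$ possible markings.

**Lemma 5.** *Let $y,y^*$ be regular orbits of $g,g^*\in\mathcal M$, where $\sup|g-g^*|\le e^{-\varepsilon T}$. Suppose that they have a common marking, follow words that agree on $[k_0,k_1]\subset I$, and satisfy $|y_{k_0}-y^*_{k_0}|\le e^{-\varepsilon T}$. Then $|y_k-y_k^*|\le2\delta_k$ on $[k_0,k_1]$.*

*Proof.* We use induction. If $\delta_{k+1}=\delta_*$, the common letter gives the bound at $k+1$. Otherwise, note that
$$|y_{k+1}-y^*_{k+1}|\le2\Lambda_1\delta_k+e^{-\varepsilon T}\le(4\Lambda_1+1)\delta_{k+1}.$$
So $|\nu_{k+1}-\nu^*_{k+1}|<\Gamma$. These two vectors are congruent modulo $\Gamma$, hence equal, and the bound follows. ∎

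Given a regular orbit $y^*$ of $g^*\in\mathcal M$, let $\Pi_k$ be the orthogonal projection onto $T_{y_k^*}M$. Define the linear maps $\Psi_k=L_k^{-1}\Pi_k:\mathbb R^N\to\mathbb R^d$. Then
$$\|\Psi_k\|\le C\theta/\delta_k\le e^{\varepsilon T}/4.\tag{2}$$

**Lemma 6.** *Let $g\in\mathcal M$ satisfy $\|g-g^*\|_{C^1}\le e^{-\varepsilon T}$. Let $x,x'\in M$ lie within $2\delta_k$ of $y_k^*$, and put $u=\Psi_k(x-x')$. Then $|x-x'|/2\le\|u\|\le1$. If $k<2T$, then also*
$$\|\Psi_{k+1}(g(x)-g(x'))-A_ku\|\le\eta\|u\|.$$

*Proof.* Write $M$ near $y_k^*$ as a graph over its tangent space. Taylor's formula gives
$$x-x'=\Pi_k(x-x')+O(\delta_k|x-x'|),$$
$$g(x)-g(x')=D_{y_k^*}g^*\,\Pi_k(x-x')+O(\delta_k|x-x'|).$$
The first identity, (R2) and (2) give the bounds on $\|u\|$. Apply $\Psi_{k+1}$ to the second. By (R1) and (2), the result differs from $A_ku$ by at most $C\theta\|u\|$. ∎

## 4. Proof of Proposition 4

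Only the bumps of level $n$ will be varied. The bump with index $j$ has **core** $\{|2^nx-j|\le1\}$, and its support lies in the open cube $U_j=\{|2^nx-j|<2\}$. The cores cover $M$.

### One orbit

A **kick set** $F$ consists of at most one time $\tau^-\in[-T,-1]$ and at most one time $\tau^+\in[0,T-1]$. Put $t^\pm=|\tau^\pm|$ if $\tau^\pm$ is present, and $t^\pm=T$ otherwise.

**Lemma 7.** *Fix a word $w$, points $z,z'\in\mathbb R^N$, a kick set $F$, and distinct bumps $j_\tau$ for $\tau\in F$. Fix all coefficients except $b=(b_\tau)_{\tau\in F}$, where $b_\tau=a_{n,j_\tau}$, and write $g_b=f^a$. Let $E$ be the set of $b$ for which $g_b$ has a regular orbit $y$ following $w$ such that:*

* *$|y_{-2T}-z|\le2\rho$ and $|y_0-z'|\le2\rho$;*
* *for each $\tau\in F$, the point $y_\tau$ lies in the core of $j_\tau$, and $y_k\notin U_{j_\tau}$ for $k\ne\tau$.*

*Then $\mathbb P(E)\le e^{H(t^-+t^+)+O(\varepsilon T)}\rho^D$.*

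*Proof.* Cover $E$ by $e^{O(\varepsilon T)}$ compact sets, by prescribing a marking of $y$ and a closed cube of side $e^{-2\varepsilon T}$ containing $b$. Let $E'$ be a nonempty one of these sets. We claim that for each $\tau\in F$, with $t=|\tau|$,
$$\operatorname{Leb}\{b_\tau:b\in E'\}\le e^{O(\varepsilon T)}\prod_i\min\{1,\rho e^{|\lambda_i|t}\}.\tag{3}$$
The product is over the minus side if $\tau<0$ and over the plus side if $\tau\ge0$.

The claim implies the lemma. Indeed, $\min(1,s)\le s^{\gamma_i}$, so the product is at most $\rho^{D^\pm}e^{Ht^\pm}$. If $\tau^\pm$ is absent, then $\rho^{D^\pm}e^{Ht^\pm}\ge\rho^de^{HT}\ge1$. Finally, $E'$ is contained in the product of its projections.

*Step 1: differences of orbits.* Choose $b^*\in E'$ with an associated orbit $y^*$, and use it to define $\Psi_k$. For $b\in E'$ we have $\|g_b-g_{b^*}\|_{C^1}\le C|b-b^*|\le e^{-\varepsilon T}$. Also $4\rho\le e^{-\varepsilon T}$. By Lemma 5, every orbit associated with $E'$ stays within $2\delta_k$ of $y_k^*$.

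Take $b,b'\in E'$ with orbits $y,y'$, and put $u_k=\Psi_k(y_k-y'_k)$. By Lemma 6 and (2),
$$\|u_k\|\le1,\qquad\|u_{-2T}\|\le\rho e^{\varepsilon T},\qquad\|u_0\|\le\rho e^{\varepsilon T}.\tag{4}$$
If $k\notin F$, then $g_b(y_k')=g_{b'}(y_k')$. So by Lemma 6 the step from $u_k$ to $u_{k+1}$ is a step of a chain. For $\tau\in F$, the vector
$$v=\Psi_{\tau+1}\big(g_b(y_\tau)-g_b(y'_\tau)\big)$$
extends to time $\tau+1$ the chain that arrives at $u_\tau$. The next chain starts from $v'=u_{\tau+1}$.

*Step 2: the kick.* We have
$$v'-v=\Psi_{\tau+1}\big(g_b(y'_\tau)-g_{b'}(y'_\tau)\big).$$
Before $\pi$ is applied, the two points on the right differ by exactly $c_n(b_\tau-b'_\tau)$. They lie within $C\delta_\tau$ of the point $\tilde y=(f+\Phi_a)(y_\tau^*)$, computed at $b=b^*$. By (2),
$$v'-v=c_n\Psi_{\tau+1}D_{\tilde y}\pi\,(b_\tau-b'_\tau)+O(\theta c_n|b_\tau-b_\tau'|).$$

Let $\mathcal T=T_{y^*_{\tau+1}}M$. Since $\kappa$ is small, $D_{\tilde y}\pi$ restricts to a map $\mathcal T\to\mathcal T$ within $1/2$ of the identity. By (R2), the isomorphism
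$$\mathcal L=c_n\Psi_{\tau+1}D_{\tilde y}\pi|_{\mathcal T}:\mathcal T\to\mathbb R^d$$
satisfies $\|\mathcal Le\|\ge c_n|e|/2$.

Suppose that $b_\tau-b_\tau'\in\mathcal T$, and put $\zeta=\mathcal L(b_\tau-b_\tau')$. Then
$$\|v'-v-\zeta\|\le\|\zeta\|/2,\qquad\|\zeta\|\le1.$$
The second bound follows from (2) and the size of the cube containing $b,b'$.

*Step 3: weak directions are constrained.* Let $i$ be on the side of $\tau$. Put $\chi=|\lambda_i|$ and $R=10\rho e^{\chi(t+1)+5\varepsilon T}$. We apply Lemma 1 together with (4).

If $\tau<0$, put $J=[-\chi,0]$.

* If some $\lambda\le0$ is visible in $v$, comparison with time $-2T$ gives $\|v\|\le R$.
* If some $\lambda\ge-\chi$ is visible in $v'$, comparison with time $0$ gives $\|v'\|\le R$.

If $\tau\ge0$, put $J=(0,\chi]$.

* If some $\lambda\le\chi$ is visible in $v$, comparison with time $0$ gives $\|v\|\le R$.
* If some $\lambda>0$ is visible in $v'$, comparison with time $2T$ gives $\|v'\|\le10e^{-\alpha T+4\varepsilon T}\le R$.

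In both cases Lemma 2 yields
$$\zeta\in\bigoplus_{\lambda\in J}V_\lambda\quad\Longrightarrow\quad\|\zeta\|\le e^{6\varepsilon T}\min\{1,\rho e^{|\lambda_i|t}\}.\tag{5}$$

*Step 4: volume.* Intersect $\{b_\tau:b\in E'\}$ with a translate of $\mathcal T$. Translate the intersection into $\mathcal T$ and apply $\mathcal L$. This gives a compact set $Y\subset\mathbb R^d$ of diameter at most $1$.

List the coordinates on the side of $\tau$ first, in order of increasing $|\lambda_i|$. By (5) and Lemma 3, $\operatorname{Leb}(Y)$ is bounded by the right side of (3). Undoing $\mathcal L$ costs a factor at most $(C/c_n)^d=e^{o(T)}$. Integration over the translates of $\mathcal T$ proves (3). ∎

### Many orbits

Fix an integer $q\geq1$. Consider tuples $\mathbf w=(w^1,\dots,w^q)$ of normal words that agree on $[-2T,-T)$. Repetitions are allowed.

A time $k\in I$ is **fresh for $i$** if
$$w^i[k]\ne w^{i'}[l]\quad\text{whenever }i'\le i,\ l\in I,\ (i',l)\ne(i,k).$$
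Let $F_i$ consist of the last fresh time in $[-T,-1]$ and the first fresh time in $[0,T-1]$, when these exist. This kick set and its numbers $t_i^\pm$ depend only on $w^1,\dots,w^i$.

**Counting words.** Fix the common restriction to $[-2T,-T)$, the words $w^1,\dots,w^{i-1}$, and the values $t_i^\pm$. We claim that the number of possibilities for $w^i$ is at most
$$e^{H(3T-t_i^--t_i^+)+O(\varepsilon T)}.\tag{6}$$

By (W1), this bound holds for the letters in $[-T,-t_i^-]$ and $[t_i^+,2T+m)$. No time in the remaining interval $(-t_i^-,t_i^+)$ is fresh. Read this interval from left to right, as follows.

* If the block $w^i[k]$ at the current position occurs in an earlier word, record where it occurs and advance by $m$.
* Otherwise the block occurs elsewhere in $w^i$. Record $k$ and the letter $w_k^i$, and advance by $1$.

The record determines all the letters in the interval. There are at most $2T/m+1$ steps of the first kind, each with at most $5qT$ outcomes, so they contribute $e^{o(T)}$ possibilities. By (W2), there are at most $\varepsilon^2T/|\mathcal A|$ steps of the second kind, and they contribute $e^{O(\varepsilon T)}$ possibilities. This proves (6).

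**Probability of a tuple.** Fix a $\rho$-dense set in $[0,1]^N$ with at most $(2/\rho)^N$ points. For $z,z'$ in this set, let $\Omega(\mathbf w,z,z')$ be the event that $f^a$ has a bundle containing $w^1,\dots,w^q$ whose orbits lie within $2\rho$ of $z$ at time $-2T$ and within $2\rho$ of $z'$ at time $0$. We claim that
$$\mathbb P(\Omega(\mathbf w,z,z'))\le\prod_{i=1}^q e^{H(t_i^-+t_i^+)+O(\varepsilon T)}\rho^D.\tag{7}$$

On this event write $y^i=y^{w^i}$. For each $\tau\in F_i$, choose a bump $j_{i,\tau}$ whose core contains $y^i_\tau$. By freshness and (B2),
$$y^{i'}_l\notin U_{j_{i,\tau}}\quad\text{whenever }i'\le i\text{ and }(i',l)\ne(i,\tau).$$
In particular, the chosen bumps are distinct. There are $e^{o(T)}$ choices of bumps, so it suffices to bound the probability for a fixed choice.

Put $b^i=(a_{n,j_{i,\tau}})_{\tau\in F_i}$. Let $E_i$ be the event that $f^a$ has an orbit that satisfies the conditions of Lemma 7 for $w^i,z,z',F_i,(j_{i,\tau})$ and also avoids every $U_{j_{i',\tau}}$ with $i'>i$. The event under consideration is contained in $E_1\cap\dots\cap E_q$.

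Changing $b^{i'}$ with $i'>i$ changes neither the map nor its derivative along such an orbit. So $E_i$ does not depend on these coefficients. Moreover, Lemma 7 bounds the conditional probability of $E_i$ given all coefficients other than $b^i$. Integrating successively over $b^q,b^{q-1},\dots,b^1$ proves (7).

**The moment bound.** A largest bundle yields $\mathcal N_T(f^a)^q$ tuples, all with the same $z,z'$. Sum (7) over $w^q$, then over $w^{q-1}$, and so on, using (6) each time. The exponential factors involving $t_i^\pm$ cancel, and each pair $(t_i^-,t_i^+)$ takes at most $(T+1)^2$ values. Summing also over $z,z'$ and the common initial restriction gives
$$\mathbb E\big[\mathcal N_T(f^a)^q\big]\le(2/\rho)^{2N}|\mathcal A|^T\big(e^{3HT+C\varepsilon T}\rho^D\big)^q,$$
where $C$ does not depend on $q$ or $\kappa$.

Take $C_0=C+1$. By Markov's inequality, the probability in Proposition 4 is at most $(2/\rho)^{2N}|\mathcal A|^Te^{-q\varepsilon T}$. For a sufficiently large fixed $q$, this is at most $e^{-KT}$. ∎

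## 5. From invariant measures to bundles

In this section $g$ is a fixed map with $\|g\|_{C^2}\le\Lambda$, and $\mu$ is an admissible measure of entropy $h$. Let $(\hat M,\hat\mu,\sigma)$ be the natural extension. Its points are the full orbits $x=(x_k)_{k\in\mathbb Z}$, and $\sigma$ is the shift. By Ruelle's inequality, $\mu$ has a positive exponent and $h\le C$.

Besides the theorems of Birkhoff and Shannon–McMillan–Breiman, we use two known results.

**Oseledets–Pesin reduction** [BP]. For every $\varepsilon>0$ there are measurable isomorphisms $L(x):\mathbb R^d\to T_{x_0}M$ and a measurable function $\ell(x)<\infty$ with the following properties. The matrix $L(\sigma x)^{-1}D_{x_0}g\,L(x)$ is block diagonal, with one block for each distinct exponent $\lambda_i(\mu)$. The singular values of that block lie between $e^{\lambda_i(\mu)-\varepsilon/2}$ and $e^{\lambda_i(\mu)+\varepsilon/2}$. Moreover,
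$$\|L(x)\|\le\tfrac12,\qquad\|L(x)^{-1}\|\le\ell(x),\qquad\tfrac12\le\ell(\sigma x)/\ell(x)\le2.$$

**Entropy is carried by unstable manifolds** ([LY1, Part I]; for non-invertible maps, [QZ] and [QXZ, Chapter VII]). There is a measurable partition $\xi$ of $\hat M$ such that $\sigma^{-1}\xi$ refines $\xi$, $H_{\hat\mu}(\sigma^{-1}\xi\mid\xi)=h$, and, for almost every $x$,
$$\limsup_{k\to\infty}\tfrac1k\log|x_{-k}-x'_{-k}|<0\quad\text{for all }x'\in\xi(x).$$
This holds also in the presence of zero exponents. We write $\hat\mu^\xi_x$ for the conditional measures.

### Choosing the datum

Choose $c,C_1>0$ such that the set
$$S_0=\Big\{x:\ \hat\mu^\xi_x\{x':|x_{-k}-x'_{-k}|\le C_1e^{-ck}\text{ for all }k\ge0\}>\tfrac12\Big\}$$
has positive measure. Two sets of conditional measure greater than $1/2$ intersect. So any $x,x'\in S_0$ in the same atom of $\xi$ satisfy
$$|x_{-k}-x'_{-k}|\le2C_1e^{-ck}\qquad(k\ge0).\tag{8}$$

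Fix a rational $\alpha>0$ smaller than $1$, $h/d$, $c/2$ and every nonzero $|\lambda_i(\mu)|/2$. This number stays fixed when we later let $\varepsilon\to0$.

Given a small rational $\varepsilon>0$, choose a rational $H\in(h,h+\varepsilon)$. Choose rationals $\lambda_i$ with the same signs and multiplicities as the $\lambda_i(\mu)$, and with
$$|\lambda_i(\mu)|-\varepsilon/2\le|\lambda_i|\le|\lambda_i(\mu)|.$$
Then $D\ge D(\mu)$, and $D\to D(\mu)$ as $\varepsilon\to0$. Choose $\theta$ as required of a datum.

Next choose $\delta_*$ so small that $\hat\mu\{\ell>\theta/(2\delta_*)\}<\varepsilon^2/5$ and every finite partition of $M$ of diameter at most $\delta_*$ has dynamical entropy greater than $h-\varepsilon$. Let $\delta(x)$ be the largest power of $2$ not exceeding $\min\{\delta_*,\theta/(2\ell(x))\}$.

For $s\in(0,1)^N$, define letters $w_k(x)=\lfloor x_k/\delta_*+s\rfloor\in\mathcal A$. Let $\partial$ be the union of the hyperplanes of the corresponding grid. By Fubini's theorem we can choose $s$ so that
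$$\int\operatorname{dist}(\cdot,\partial)^{-1/2}\,d\mu<\infty.\tag{9}$$
Note that $|x_k/\delta_*-w_k(x)|$ is bounded by a constant less than $1$.

Let $P$ be the partition of $\hat M$ given by $w_0$. Its dynamical entropy $h_0$ lies in $(h-\varepsilon,h]$. The entropy of $w_0$ conditioned on sufficiently many preceding letters is therefore less than $H$. Approximating these conditional probabilities by positive rationals gives a Markov measure $\beta$ whose negative log transition probability has $\hat\mu$-mean less than $H$. This completes the datum.

For a partition $Q$, write $Q^l=\bigvee_{k=0}^{l-1}\sigma^{-k}Q$.

**Lemma 8.** *There are a set $S\subset S_0$ of positive measure and a constant $C_2$ such that, for almost every $x$, every $l$ and every atom $Y$ of $P^l$,*
$$\hat\mu^\xi_x(S\cap Y)\le C_2^3\,e^{-l(h-3\varepsilon)}.$$

*Proof.* Since $h<\infty$, almost every atom of $\xi$ consists, modulo a null set, of countably many atoms of $\sigma^{-1}\xi$. Number these measurably in order of decreasing conditional measure. The numbering defines a countable partition $Z$ with $\xi\vee Z=\sigma^{-1}\xi$. The $k$-th atom has conditional measure at most $1/k$, so the logarithm of the index has integral at most $h$. Hence $Z$ has finite entropy.

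By the chain rule and Birkhoff's theorem, $\hat\mu^\xi_x(Z^l(x))=e^{-lh+o(l)}$ almost everywhere. Apply also the Shannon–McMillan–Breiman theorem to $P$ and to $P\vee Z$. We obtain $C_2$ and a set $S\subset S_0$ of positive measure such that, for all $x\in S$ and all $l$,
$$\hat\mu^\xi_x(Z^l(x))\le C_2e^{-l(h-\varepsilon)},\qquad\hat\mu(P^l(x))\le C_2e^{-l(h-\varepsilon)},$$
$$\hat\mu((P\vee Z)^l(x))\ge C_2^{-1}e^{-l(h+\varepsilon)}.$$
By the last two inequalities, $S\cap Y$ meets at most $C_2^2e^{2\varepsilon l}$ atoms of $Z^l$. The first inequality finishes the proof. ∎

Let $G_T$ be the set of $x\in\hat M$ such that:

* **(G1)** $\delta(\sigma^kx)=\delta_*$ for all but at most $\varepsilon^2T$ indices $k\in I$;
* **(G2)** $\operatorname{dist}(x_k,\partial)>2^{-n/2}$ for $-2T\le k<2T+m$;
* **(G3)** the word $w(x)=(w_k(x))$ is normal;
* **(G4)** $\sigma^ix\in S$ for some $i\in[-T+\varepsilon T,-T+2\varepsilon T]$.

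For $x\in G_T$, the orbit $(x_k)_{k\in I}$ follows $w(x)$. It is regular, with $L_k=L(\sigma^kx)$ and $\delta_k=\delta(\sigma^kx)$.

**Lemma 9.** *Almost every $x$ belongs to $G_T$ for all large $T$.*

*Proof.* Birkhoff's theorem for $\sigma$ and $\sigma^{-1}$ controls sums over all subintervals of $[-3T,3T]$ with a uniform error $o(T)$. This gives (G1), (G4) and (W1). By (9), the probability that (G2) fails is at most a constant times $T2^{-n/4}$, which is summable in $T$.

It remains to prove (W2). Let $S_1$ be the set of $x$ such that, for every $l\ge l_0$, the conditional probability of $P^l(x)$ given the letters at negative times is at most $e^{-lh_0/2}$. By the chain rule and Birkhoff's theorem, we can choose $l_0$ so that $\hat\mu(\hat M\setminus S_1)<\varepsilon^2/(10|\mathcal A|)$.

Let $k<l$. Given the letters before time $l$, the equation $w[k]=w[l]$ determines the block $w[l]$, even if the two blocks overlap. Therefore
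$$\hat\mu\{x:\ w(x)[k]=w(x)[l],\ \sigma^lx\in S_1\}\le e^{-mh_0/2}.$$
The sum of these bounds over $k,l\in I$ and over $T$ is finite. So, almost surely and for large $T$, every occurrence of a block other than its first is at a time $l$ with $\sigma^lx\notin S_1$. The number of indices counted in (W2) is at most twice the number of such times. Birkhoff's theorem now gives (W2). ∎

### The lower bound

Put $K_0=5\log\Lambda_1+2$. Say that $T$ is **tame** for $g$ and the datum if there is a $C^1$ map $g'$ with
$$\|g'-g\|_{C^1}\le e^{-K_0T}\qquad\text{and}\qquad\mathcal N_T(g')\le e^{3HT+C_0\varepsilon T}\rho^D.$$

**Lemma 10.** *If $T$ is large and tame, then every Borel set $B\subset M$ of diameter at most $\rho/2$ satisfies*
$$\hat\mu\{x\in G_T:x_0\in B\}\le\rho^De^{O(\varepsilon T)}.$$

*Proof.* Fix $i$ in the range in (G4) and an atom $\Xi$ of $\xi$. Put
$$X=\{x\in G_T:\ \sigma^ix\in S\cap\Xi,\ x_0\in B\}.$$
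We show that the words $w(x)$, $x\in X$, form a bundle for $g'$.

Let $x,x'\in X$. By (8), we have $|x_{-2T}-x'_{-2T}|\le2C_1e^{-cT}\le\rho/2$. Also $|x_0-x_0'|\le\rho/2$. For $k<-T$, (8) gives
$$|x_k-x_k'|\le2C_1e^{-c\varepsilon T}<2^{-n/2}.$$
By (G2), the two words agree on $[-2T,-T)$.

If $k,l\in I$ and $|x_k-x'_l|<4\cdot2^{-n}$, then for $0\le j<m$,
$$|x_{k+j}-x'_{l+j}|\le4\Lambda_1^m2^{-n}<2^{-n/2}.$$
By (G2) again, $w(x)[k]=w(x')[l]$.

Choose one $x\in X$ for each word, and let $y$ be the $g'$-orbit with $y_{-2T}=x_{-2T}$. By the choice of $K_0$, we have $|y_k-x_k|\le e^{-2T}$ on $I$. So $y$ follows $w(x)$, and (B1) and (B2) hold.

As frames along $y$, use $L(\sigma^kx)$ followed by the orthogonal projection onto $T_{y_k}M$. Condition (R2) persists because it held with a factor $2$ to spare. The error in (R1) is $O(e^{\varepsilon T-2T})\le\theta$. Thus we have a bundle for $g'$.

It follows that $\sigma^iX\subset S\cap\Xi$ meets at most $\mathcal N_T(g')$ atoms of $P^{2T-i}$. Since $2T-i\ge(3-2\varepsilon)T$, Lemma 8 bounds its conditional measure by
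$$\mathcal N_T(g')\,e^{-3HT+O(\varepsilon T)}\le\rho^De^{O(\varepsilon T)}.$$
Integrate over $\Xi$ and sum over $i$. ∎

Let $\nu\le\mu$ be the image under $x\mapsto x_0$ of the restriction of $\hat\mu$ to $\bigcap_{T\ge T_0}G_T$. By the differentiation theorem for measures in $\mathbb R^N$, the ratio $\nu(B(z,r))/\mu(B(z,r))$ has a positive limit as $r\to0$ for $\nu$-almost every $z$. Apply Lemma 10 to $\nu$, and let $T_0\to\infty$ using Lemma 9. We conclude that, for $\mu$-almost every $z$,
$$\mu(B(z,\rho/4))\le\rho^{D-C\varepsilon/\alpha}\quad\text{for all large tame }T.\tag{10}$$

### The upper bound

**Lemma 11.** *For every $C^2$ map and every admissible $\mu$, the upper pointwise dimension is at most $D(\mu)$ almost everywhere.*

*Proof.* On each side we choose a time $t^\pm\in[0,T]$. If all $\gamma_i=1$ on that side, take $t^\pm=0$. Otherwise let $\chi>0$ be the least $|\lambda_i|$ on that side with $\gamma_i<1$, and take $t^\pm=\lfloor\alpha T/\chi\rfloor$. In the second case, $\sum\gamma_i|\lambda_i|=H$ on that side. Since $\gamma$ is greedy, in both cases
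$$Ht^\pm+\sum_{i\text{ on the side}}\max\{0,\alpha T-|\lambda_i|t^\pm\}=\alpha TD^\pm+o(T).\tag{11}$$

Divide $G_T$ into classes by prescribing the letters on $[-t^-,t^+]$, a marking, and a cube of side $e^{-\varepsilon T}$ containing $x_{-t^-}$. There are at most $e^{H(t^-+t^+)+O(\varepsilon T)}$ classes.

Fix a class and define $\Psi_k$ using one of its orbits. For $x,x'$ in the class, Lemmas 5 and 6 show that $u_k=\Psi_k(x_k-x'_k)$ is a chain on $[-t^-,t^+]$ with $\|u_k\|\le1$. If $\lambda_i$ is visible in $u_0$, Lemma 1 gives
$$\|u_0\|\le r_i:=\min\{1,10e^{-|\lambda_i|t^\pm+2\varepsilon T}\},$$
where the sign is the side of $i$.

Let $Y$ be the set of points $\Psi_0x_0$ for $x$ in the class. If two points of $Y$ differ by at most $s'$ in every block with $r_i>s'$, then they differ by at most $s'$, because a block attaining the norm is visible. Hence, for $s'<s$, a subset of $Y$ of diameter at most $s$ splits into at most $C(s/s')^{\#\{i:\,r_i>s'\}}$ sets of diameter at most $s'$.

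Apply this repeatedly, descending from $1$ to $\rho$ through the values $r_i\in(\rho,1)$. We cover $Y$ by $C\prod_i\max\{1,r_i/\rho\}$ sets of diameter at most $\rho$. By Lemma 6 and (11), the set $\{x_0:x\in G_T\}$ is therefore covered by $\rho^{-D}e^{C\varepsilon T}$ sets of diameter at most $2\rho$.

It follows that the points $x\in G_T$ with $\mu(B(x_0,3\rho))<\rho^De^{-(C+1)\varepsilon T}$ have total measure at most $e^{-\varepsilon T}$. By the Borel–Cantelli lemma and Lemma 9, the upper pointwise dimension is at most $D+(C+1)\varepsilon/\alpha$ almost everywhere. Let $\varepsilon\to0$. ∎

## 6. Proofs of the main results

**Proof of Theorem A(1).** Choose $\Lambda$ bounding the $C^2$ norms of all $f_p$ and $f_p^a$. The map $p\mapsto f_p^a$ is Lipschitz in the $C^1$ norm, uniformly in $a$. So for each $T$ there is a net of parameters, independent of $a$ and of cardinality at most exponential in $T$, such that every $f_p^a$ is within $e^{-K_0T}$ in $C^1$ of some $f_{p'}^a$ with $p'$ in the net.

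Apply Proposition 4 with large $K$, sum over the net, and use the Borel–Cantelli lemma. There are countably many data. Hence, almost surely, for every datum with this $\Lambda$, all large $T$ are tame for all the maps $f_p^a$.

Fix such an $a$, any $p$, and any admissible measure $\mu$ of $f_p^a$. Consecutive values of $\rho$ have constant ratio, so (10) shows that the lower pointwise dimension is at least $D(\mu)-C\varepsilon/\alpha$ almost everywhere. Let $\varepsilon\to0$ and apply Lemma 11. ∎

**Proof of Theorem A(2).** For each datum, consider the maps $g$ satisfying $\mathcal N_T(g)\le e^{3HT+C_0\varepsilon T}\rho^D$ for infinitely many $T$. They form a $G_\delta$ set, because $\mathcal N_T$ is upper semicontinuous and integer valued.

If $\|f\|_{C^2}<\Lambda$, this set almost surely contains $f^a$, by Proposition 4. Also $f^a\to f$ in $C^r$ as $\kappa\to0$. So its complement in the open set $\{\|f\|_{C^2}<\Lambda\}$ is meagre.

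Remove these countably many meagre sets. For every remaining $g$ and every datum with $\Lambda>\|g\|_{C^2}$, infinitely many $T$ are tame. Now (10) and Lemma 11 give the result. ∎

**Proof of Corollary C.** We use the following statements from [LY1, Part II].

* Each distinct nonzero exponent has a partial dimension, lying between $0$ and its multiplicity.
* For each sign, the sum of the partial dimensions weighted by the absolute values of the exponents equals $h$.
* The conditional measures on a strong unstable manifold have dimension equal to the sum of the corresponding partial dimensions.
* The upper pointwise dimension of $\mu$ is at most the sum of all partial dimensions plus the multiplicity of the exponent $0$.

If $h=0$, all partial dimensions vanish. If $h>0$, distribute each partial dimension evenly over its multiplicity, and give zero exponents weight $1$. The resulting vector is feasible in (1). By Theorem A its sum is at least $D(\mu)$. So it is a maximizer, and it is greedy.

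A Gibbs $u$-state has absolutely continuous conditional measures on a strong unstable foliation. If it is ergodic, its top exponent therefore has full partial dimension. By greediness, so does every positive exponent. Hence $h=\sum_{\lambda_i(\mu)>0}\lambda_i(\mu)$, which characterizes SRB measures [LY1, Part I]. Finally, ergodic Gibbs $u$-states exist on every attractor of the stated kind [PS]. ∎

**Proof of Corollary D.** Let $s_0$ be the zero of the subadditive pressure. The upper box dimension of the repeller is at most $s_0$ [FS, Part I]. The subadditive variational principle [CFH] gives $s_0=\sup D(\mu)$, where the supremum is over ergodic measures on the repeller; see also [LPTX, §1]. Measures of zero entropy contribute $0$.

Ergodic measures on a $C^2$ repeller are exact dimensional [QX]. So, by either part of Theorem A, each one of positive entropy has Hausdorff dimension $D(\mu)$. The repeller therefore has Hausdorff dimension at least $s_0$. ∎

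**Proof of Corollary E.** Code the inverse limit of $X$ by a subshift of finite type $\Sigma$, using a fine Markov partition [Ru]. Let $p:\Sigma\to X$ be the coding map. Covering a local stable slice by the images of past cylinders gives the usual upper bound $\min\{1,t^s\}$. So assume $t^s>0$.

The measure $\mu$ has exponents $\lambda^s<0<\lambda^u$ and entropy $h=t^s|\lambda^s|$. By Theorem A, its dimension is $h/\lambda^u+\min\{1,t^s\}$. It is the image under $p$ of a Gibbs measure which, on each one-cylinder, is boundedly equivalent to a product $\nu^-\times\nu^+$ of measures on pasts and futures.

For a typical $\omega=(\omega^-,\omega^+)$, let $\mu^s=p(\cdot,\omega^+)_*\nu^-$. This measure is carried by $W^s_r(p\omega)\cap X$. By bounded distortion, changing $\omega^+$ after its $k$-th symbol moves $p(\cdot,\omega^+)$ by at most $r_k=e^{-k\lambda^u+o(k)}$, uniformly in the past. Therefore
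$$\mu(B(p\omega,2r_k))\ge e^{-kh+o(k)}\,\mu^s(B(p\omega,r_k)).$$
So the lower pointwise dimension of $\mu^s$ at $p\omega$ is at least $\min\{1,t^s\}$. Fubini's theorem and the mass distribution principle complete the proof. ∎
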